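\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\scol}{scol}
\DeclareMathOperator{\reach}{reach}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\polylog}{polylog}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}

\title{\bf Graphs with Square-Root Separators have Linear Expansion and Quadratic Strong Colouring Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karol and Wood showed that sparse region intersection graphs over a proper minor-closed class have linear expansion. We extend this to every hereditary class with balanced separators of size $\OO(\sqrt n)$. More generally, separators of size $\OO(n^{1-\eps})$ imply expansion $\OO(r^{1/\eps-1})$ and strong colouring numbers $\OO(r^{1/\eps})$, and both bounds are tight for every $\eps\in(0,1)$. In particular, polynomial expansion implies polynomial strong colouring numbers, which answers a question of Joret and Wood. For string graphs of maximum density $d\geq6$, the largest possible strong $r$-colouring number is $\Theta(dr^2)$.
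\end{abstract}

\section{Introduction}\label{sec:intro}

A \defn{balanced separator} of an $n$-vertex graph $G$ is a set $S\subseteq V(G)$ such that no component of $G-S$ has more than $\frac23n$ vertices. For real numbers $c\geq1$ and $\eps\in(0,1]$, call $G$ \defn{$(c,\eps)$-separable} if every subgraph $G'$ of $G$ has a balanced separator of size at most $c|V(G')|^{1-\eps}$. It suffices to check induced subgraphs. This paper determines how dense the shallow minors of such graphs can be, and how large their strong colouring numbers can be.

We use the standard notions of graph sparsity theory \cite{Sparsity}. All graphs are finite and simple. A \defn{model} of a graph $J$ in $G$ is a family $(S_x:x\in V(J))$ of disjoint non-empty subsets of $V(G)$, called \defn{branch sets}, such that each $G[S_x]$ is connected and some edge of $G$ joins $S_x$ to $S_y$ whenever $xy\in E(J)$. If each $G[S_x]$ has radius at most $r$, then the model is \defn{$r$-shallow} and $J$ is an \defn{$r$-shallow minor} of $G$. The \defn{edge density} of a non-empty graph $J$ is $|E(J)|/|V(J)|$. Let $\nabla_r(G)$ be the largest edge density of an $r$-shallow minor of $G$; thus $\nabla_0(G)$ is the \defn{maximum density} of $G$. A class has \defn{linear} (respectively, \defn{polynomial}) \defn{expansion} if $\nabla_r$ is bounded on the class by a linear (respectively, polynomial) function of $r$.

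A \defn{region intersection graph} over a graph $H$ is the intersection graph of a family of connected subgraphs of $H$. The \defn{string graphs} (intersection graphs of curves in the plane) are the region intersection graphs over planar graphs \cite{Lee}. Karol and Wood \cite{KW} proved that if every minor of $H$ has edge density at most $t$, where $t\geq1$, then every region intersection graph $G$ over $H$ with maximum density at most an integer $d$ satisfies
\begin{equation}\label{eq:KW}
\nabla_r(G)\leq et((2r+2)d+1).
\end{equation}
Such graphs are $(\OO_t(\sqrt d),\frac12)$-separable (see below). Our first result shows that this property alone gives linear expansion.

\begin{thm}\label{thm:sqrt}
There is an absolute constant $C$ such that for every $(c,\frac12)$-separable graph $G$ and integer $r\geq0$,
$$\nabla_r(G)\leq Cc^2(r+1).$$
\end{thm}

An \defn{induced minor} of $G$ is a graph obtained from $G$ by deleting vertices and contracting edges. Let $K_h^{(1)}$ be $K_h$ with each edge subdivided once. Every $h$-vertex graph is an induced minor of $K_h^{(1)}$. Region intersection graphs over $K_h$-minor-free graphs have no $K_h^{(1)}$ induced minor, and excluding an induced minor is strictly more general (see \cite{DRSW}). Davies, Rz\k{a}\.zewski, Spalding-Jamieson and Walczak \cite{DRSW} proved that every graph with $m\geq1$ edges and no $K_h^{(1)}$ induced minor has a balanced separator of size $\OO(h\log h\sqrt m)$. So such a graph with maximum density at most $d$ is $(\OO(h\log h\sqrt d),\frac12)$-separable, and Theorem~\ref{thm:sqrt} has the following consequence.

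\begin{cor}\label{cor:induced}
For integers $h\geq2$, $d\geq1$ and $r\geq0$, every graph $G$ with maximum density at most $d$ and no $K_h^{(1)}$ induced minor satisfies
$$\nabla_r(G)=\OO\big((h\log h)^2\,d\,(r+1)\big).$$
\end{cor}

This has the same optimal dependence on $d$ and $r$ as \eqref{eq:KW}. In the special case of region intersection graphs, \eqref{eq:KW} remains better in its dependence on the excluded minor.

We in fact bound a parameter that is harder to control than $\nabla_r$. Let $\preceq$ be a total order of $V(G)$. Following Kierstead and Yang \cite{KY}, let $\reach_r(G,\preceq,v)$ be the set of vertices $w\preceq v$ that are joined to $v$ by a path of length at most $r$ whose internal vertices all come after $v$. The \defn{strong $r$-colouring number} $\scol_r(G)$ is the minimum, over all orders $\preceq$, of $\max_v|\reach_r(G,\preceq,v)|$. The following is our main result.

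\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for any $c\geq1$ and $\eps\in(0,1]$, for any integers $r\geq0$ and $q\geq1$, and for every $r$-shallow minor $J$ of a $(c,\eps)$-separable graph $G$,
$$\scol_q(J)\leq (Ccq)^{1/\eps}(r+1)^{1/\eps-1}.$$
In particular,
$$\nabla_r(G)\leq(Cc)^{1/\eps}(r+1)^{1/\eps-1}\qquad\text{and}\qquad\scol_q(G)\leq(Ccq)^{1/\eps}.$$
\end{thm}

The first special case holds since the edge density of $J$ is less than $\scol_1(J)$, and the second is the case $r=0$. Theorem~\ref{thm:sqrt} follows by taking $\eps=\frac12$. For every fixed $\eps\in(0,1)$, both special cases have the optimal order of growth (Section~\ref{sec:opt}).

It is well known that $\nabla_r(G)\leq\scol_{4r+1}(G)$ (see \cite{Zhu,BCEJM}). So one might hope to strengthen \eqref{eq:KW} to a linear bound on strong colouring numbers. This is false, already for string graphs, and the correct bound is quadratic.

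\begin{thm}\label{thm:strings}
For integers $h\geq2$ and $d,r\geq1$, every graph $G$ with maximum density at most $d$ and no $K_h^{(1)}$ induced minor satisfies
$$\scol_r(G)=\OO\big((h\log h)^2\,d\,r^2\big).$$
Conversely, for all $d\geq6$ and $r\geq1$ there is a string graph $G$ with maximum density at most $d$ and $\scol_r(G)=\Omega(dr^2)$.
\end{thm}

Joret and Wood asked whether every class with polynomial expansion has strong colouring numbers bounded by a polynomial in $r$ (see \cite{ER,BCEJM}). We show that it does, and we find the optimal exponent.

\begin{thm}\label{thm:JW}
Let $c\geq1$ and $a\geq0$ be real numbers. If $\nabla_r(G)\leq c(r+1)^a$ for every integer $r\geq0$, then for every integer $r\geq1$,
$$\scol_r(G)\leq6144\,c^2(16r)^{2a+1}.$$
\end{thm}

\subsection{Background}

Dvo\v{r}\'ak and Norin \cite{DN16} showed that a hereditary class has polynomial expansion if and only if its graphs are $(c,\eps)$-separable for some fixed $c$ and $\eps$. One direction follows from the work of Plotkin, Rao and Smith \cite{PRS}. In the other direction, the best previous bound was
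$$\nabla_r(G)=\OO(r^{1/\eps-1}\polylog r),$$
due to Esperet and Raymond \cite{ER} and Dvo\v{r}\'ak \cite{Dvorak}. Karol and Wood \cite{KW} removed the polylogarithmic factor for sparse region intersection graphs. Theorem~\ref{thm:main} removes it for all classes and all $\eps$.

Separators of size $\OO(\sqrt m)$ were stated for region intersection graphs by Lee \cite{Lee}, and for induced-minor-free graphs by Korhonen and Lokshtanov \cite{KL}. Both proofs used a step that was later found to be flawed, and \cite{DRSW} gives a correct proof. Theorems~\ref{thm:sqrt}, \ref{thm:main} and~\ref{thm:JW} do not depend on any of these results.

Zhu \cite{Zhu} first bounded strong colouring numbers in terms of expansion. To our knowledge, the best previous general bound is $\scol_r(G)\leq(6r)^r\nabla_{r-1}(G)^{3r}$, which follows from the work of Grohe et al.\ \cite{GKRSS}. It is superexponential in $r$, and it is the bound applied to string graphs in \cite{KW}. Polynomial bounds were known for particular classes, such as proper minor-closed classes \cite{HOQRS} and sparse intersection graphs of well-behaved convex shapes \cite{DMN}. Micek and Ueckerdt \cite{MU} recently showed that $D$-dimensional grids have strong colouring numbers $\Theta(r^{D-1})$.

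The work closest to ours is that of Bousquet, Cames van Batenburg, Esperet, Joret and Micek \cite{BCEJM}. Motivated by the question of Joret and Wood, they introduced bounded-radius versions of bramble number and linkedness. They showed that these parameters are polynomial in $r$ on classes with polynomial expansion, and that they give lower bounds on strong colouring numbers. Our main new tool, Lemma~\ref{lem:order}, is a converse to the latter fact.

Section~\ref{sec:upper} proves the upper bounds. Section~\ref{sec:opt} gives the lower bounds, and Section~\ref{sec:col} gives applications to colouring.

\section{Upper Bounds}\label{sec:upper}

Let $G$ be a graph, $A\subseteq V(G)$, and $R\geq1$ an integer. A set $B\subseteq V(G)$ is \defn{heavy} (with respect to $A$ and $R$) if $G[B]$ is connected with radius at most $R$, and $|B\cap A|>\frac12|A|$. Any two heavy sets intersect. A set $Z$ meets every heavy set if and only if every ball of radius $R$ in $G-Z$ contains at most $\frac12|A|$ vertices of $A$. Let $\sep_R(G)$ be the least integer $s$ such that for every $A\subseteq V(G)$ there is such a set $Z$ with $|Z|\leq s$. This is essentially the bounded-radius linkedness of \cite{BCEJM}.

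The proof has two parts. The first turns bounds on $\sep_R$ into a vertex order, and the second bounds $\sep_R$.

\subsection{Ordering Lemma}

We assign each vertex a level, and put higher levels first in the order. Levels play the role of the sizes of the objects in the geometric argument of \cite{DMN}. They are chosen to minimise an energy, which charges for high vertices and for pairs of high vertices joined by a short path through lower ones. If a vertex reaches a large set $A$, then raising a small separator for $A$ destroys quadratically many such pairs and creates only linearly many. The idea of adding vertices to a set until every other vertex reaches few of its elements goes back to the closure lemma of Drange et al.\ \cite{Drange}. Here all levels and all radii must be handled at once.

\begin{lem}\label{lem:order}
Let $G$ be a graph and $r\geq1$ an integer. Let $s_0,s_1,\ldots\geq1$ and $0<\kappa_0\leq\kappa_1\leq\cdots$ be real numbers such that $\sep_{2^{j+1}r}(G)\leq s_j$ for each $j\geq0$, and
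$$\sum_{j\geq0}\frac{s_j\kappa_{j+1}}{\kappa_j^2}\leq\frac1{128}.$$
Then there is a total order $\preceq$ of $V(G)$ such that $|\reach_{2^jr}(G,\preceq,v)|\leq\kappa_j$ for all $v\in V(G)$ and $j\geq0$.
\end{lem}

\begin{proof}
Let $r_j:=2^jr$ and $\gamma_j:=128s_j/\kappa_j^2$. By assumption,
\begin{equation}\label{eq:gamma}
\sum_{j\geq0}\gamma_j\kappa_{j+1}\leq1 .
\end{equation}
In particular, $\sum_j\gamma_j$ is finite. Also $\sum_js_j/\kappa_j\leq\frac1{128}$, so $s_j\leq\kappa_j/128$ and $\kappa_j\to\infty$.

\paragraph{Chains and their energy:}
A \defn{chain} is a sequence $X=(X_0,X_1,\dots)$ of subsets of $V(G)$ with $X_0\supseteq X_1\supseteq\cdots$, only finitely many of which are non-empty. We do not require $X_0=V(G)$. Unions and inclusions of chains are taken termwise. A path is \defn{$S$-avoiding} if none of its internal vertices is in $S$. For a chain $X$, integers $i,j\geq0$ and a vertex $v\in V(G)\setminus X_{i+1}$, define:
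\begin{itemize}
\item $B_{i,j}(X,v)$ to be the set of vertices of $X_i$ joined to $v$ by an $X_{i+1}$-avoiding path of length at most $r_j$ (possibly of length $0$), and
\item $P_{i,j}(X)$ to be the set of $2$-element subsets of $X_i$ whose elements are joined by an $X_{i+1}$-avoiding path of length at most $r_{j+1}$.
\end{itemize}
Since $v\notin X_{i+1}$ and $r_{j+1}=2r_j$, every $2$-element subset of $B_{i,j}(X,v)$ belongs to $P_{i,j}(X)$. The \defn{energy} of $X$ is
$$\Phi(X):=\sum_{i\geq0}2^i\Big(|X_i|+\sum_{j\geq0}\gamma_j|P_{i,j}(X)|\Big).$$
Say $X$ is \defn{stable} if $\Phi(X')\geq\Phi(X)$ for every chain $X'\supseteq X$. The empty chain is stable. Only finitely many chains have energy below any given bound. Hence, among the chains containing a given chain $X$, there is one of minimum energy. It is stable, and its energy is at most $\Phi(X)$.

We will show that
\begin{equation}\label{eq:goal}
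|B_{i,j}(X,v)|\leq\kappa_j\quad\text{for every stable chain $X$, all $i,j\geq0$ and all $v\notin X_{i+1}$.}
\end{equation}
This implies the lemma, as follows. Take a stable chain $X$ with $X_0=V(G)$. Define the level of $v$ to be the largest $i$ with $v\in X_i$, and order $V(G)$ by non-increasing level. If $v$ has level $i$, then every vertex before $v$ is in $X_i$, and no vertex after $v$ is in $X_{i+1}$. Thus $\reach_{r_j}(G,\preceq,v)\subseteq B_{i,j}(X,v)$.

Suppose that \eqref{eq:goal} fails. Consider the ratios $|B_{i,j}(X,v)|/\kappa_j$ over all stable chains $X$ and all $i$, $j$ and $v\notin X_{i+1}$. The numerators are integers at most $|V(G)|$ and $\kappa_j\to\infty$, so only finitely many values greater than $1$ occur. Let $\theta>1$ be the largest.

\begin{claim}\label{cl:merge}
Let $X$ be a stable chain, let $Y$ be any chain, and let
$$\Lambda(X,Y):=\sum_{i,j\geq0}2^i\gamma_j\,|P_{i,j}(X)\setminus P_{i,j}(X\cup Y)|.$$
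Then $\Phi(X\cup Y)\leq\Phi(X)+2\theta\,\Phi(Y)-\Lambda(X,Y)$. Consequently, $\Lambda(X,Y)\leq2\theta\,\Phi(Y)$.
\end{claim}

\begin{proof}
Consider a pair in $P_{i,j}(X\cup Y)\setminus P_{i,j}(X)$. Its elements are joined by a path of length at most $r_{j+1}$ that is both $X_{i+1}$-avoiding and $Y_{i+1}$-avoiding. So the pair is not contained in $X_i$. If it is contained in $Y_i$, then it belongs to $P_{i,j}(Y)$. Otherwise it is $\{x,y\}$ with $x\in X_i$ and $y\in Y_i\setminus X_i$. In this case $y\notin X_{i+1}$ and $x\in B_{i,j+1}(X,y)$, so each $y$ is in at most $\theta\kappa_{j+1}$ such pairs. Therefore
$$|P_{i,j}(X\cup Y)|\leq|P_{i,j}(X)|-|P_{i,j}(X)\setminus P_{i,j}(X\cup Y)|+|P_{i,j}(Y)|+\theta\kappa_{j+1}|Y_i|.$$
Multiply by $2^i\gamma_j$ and sum over $i$ and $j$. By \eqref{eq:gamma} and since $|X_i\cup Y_i|\leq|X_i|+|Y_i|$,
$$\Phi(X\cup Y)\leq\Phi(X)-\Lambda(X,Y)+\Phi(Y)+\theta\sum_{i\geq0}2^i|Y_i|.$$
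The last two terms add up to at most $(1+\theta)\Phi(Y)\leq2\theta\,\Phi(Y)$. The final assertion holds because $\Phi(X\cup Y)\geq\Phi(X)$.
\end{proof}

\begin{claim}\label{cl:cover}
For every $Z\subseteq V(G)$ and $i\geq0$ there is a stable chain $Y$ with $Z\subseteq Y_i$ and $\Phi(Y)\leq2^{i+2}\theta|Z|$.
\end{claim}

\begin{proof}
We use induction on $|Z|$. For $Z=\emptyset$ take the empty chain. Otherwise let $z\in Z$, and let $Y'$ be the stable chain obtained for $Z\setminus\{z\}$. Let $Y''$ be the chain with $Y''_0=\dots=Y''_i=\{z\}$ and all other terms empty, so $\Phi(Y'')<2^{i+1}$. By Claim~\ref{cl:merge}, $\Phi(Y'\cup Y'')\leq\Phi(Y')+2^{i+2}\theta$. Let $Y$ be a chain of minimum energy containing $Y'\cup Y''$.
\end{proof}

\paragraph{The extremal set:}
Choose a stable chain $X$ and $i,j,v$ such that $A:=B_{i,j}(X,v)$ has size exactly $\theta\kappa_j$. There is a set $Z$ with $|Z|\leq s_j\leq|A|/128$ such that every ball of radius $r_{j+1}$ in $G-Z$ contains at most $\frac12|A|$ vertices of $A$. By Claim~\ref{cl:cover} there is a chain $Y$ with $Z\subseteq Y_{i+1}$ and $\Phi(Y)\leq2^{i+3}\theta s_j$. By Claim~\ref{cl:merge},
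\begin{equation}\label{eq:loss}
\Lambda(X,Y)\leq2^{i+4}\theta^2s_j .
\end{equation}

On the other hand, for each $x\in A\setminus Z$, at least $\frac12|A|-|Z|$ vertices $y\in A\setminus Z$ satisfy $\dist_{G-Z}(x,y)>r_{j+1}$. Each such pair $\{x,y\}$ is in $P_{i,j}(X)$, since it is a subset of $A$. It is not in $P_{i,j}(X\cup Y)$, since every $Y_{i+1}$-avoiding path from $x$ to $y$ lies in $G-Z$. The number of these pairs is at least
$$\tfrac12\big(|A|-|Z|\big)\big(\tfrac12|A|-|Z|\big)>\tfrac18|A|^2 .$$
Hence $\Lambda(X,Y)>2^i\gamma_j\theta^2\kappa_j^2/8=2^{i+4}\theta^2s_j$, contradicting \eqref{eq:loss}. This proves \eqref{eq:goal}.
\end{proof}

For polynomial bounds, Lemma~\ref{lem:order} loses only a constant factor.

\begin{cor}\label{cor:poly}
Let $c\geq1$ and $b\geq0$. If $\sep_R(G)\leq cR^b$ for every integer $R\geq1$, then $\scol_r(G)\leq512\,c\,(4r)^b$ for every integer $r\geq1$.
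\end{cor}

\begin{proof}
Let $s_j:=c(2^{j+1}r)^b$ and $\kappa_j:=512\,c\,(4r)^b\,2^{(b+1)j}$. Then $s_j\kappa_{j+1}/\kappa_j^2=2^{-j}/256$. So Lemma~\ref{lem:order} applies, and $\scol_r(G)\leq\kappa_0$.
\end{proof}

\subsection{Small Model Lemma}

The next lemma adapts an argument of Bousquet et al.\ \cite{BCEJM} for complete graphs, which is in the tradition of \cite{AST,PRS}. We need it for sparse graphs $H$, with control on the size of the model.

\begin{lem}\label{lem:model}
Let $G$ and $H$ be graphs, let $R\geq1$ be an integer, and let $s:=|V(H)|+6R|E(H)|$. If $\sep_R(G)>s$, then $G$ contains a $3R$-shallow model of $H$ whose branch sets have at most $s$ vertices in total.
\end{lem}

\begin{proof}
Fix $A\subseteq V(G)$ such that no set of at most $s$ vertices meets every heavy set. A \defn{partial model} is a $3R$-shallow model $(S_x:x\in I)$ of $H[I]$ in $G$, for some possibly empty $I\subseteq V(H)$, such that $|S_x|\leq1+3R\deg_H(x)$ for each $x\in I$. Choose a partial model such that $Z:=\bigcup_{x\in I}S_x$ meets as many heavy sets as possible and, subject to this, $|I|$ is minimum. Then $|Z|\leq s$, so it suffices to show that $I=V(H)$.

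Suppose that $y\in V(H)\setminus I$. Since $|Z|\leq s$, some heavy set $B$ is disjoint from $Z$. Let $u$ be a centre of $G[B]$. Consider $x\in I$. By the minimality of $I$, some heavy set $B_x$ meets $S_x$ and no other branch set. Since $B\cap B_x\neq\emptyset$, there is a walk of length at most $R+2R$ from $u$ to $S_x$ inside $B\cup B_x$. Every vertex of $Z$ on this walk is in $S_x$. Stopping just before the first such vertex, we obtain a path $P_x$ in $G-Z$, of length less than $3R$, from $u$ to a neighbour of $S_x$.

Let $S_y$ consist of $u$ and the vertices of the paths $P_x$ with $x\in I\cap N_H(y)$. Adding $S_y$ gives a partial model that meets $B$, as well as every heavy set that meets $Z$. This contradicts our choice.
\end{proof}

\subsection{Combining the Lemmas}

Let $\tw(G)$ denote the treewidth of $G$, which does not increase under taking minors. We use two known facts.
\begin{enumerate}
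\item[(T1)] If every induced subgraph of $G$ has a balanced separator of size at most $k$, then $\tw(G)\leq15k$ \cite{DN19}.
\item[(T2)] There is an absolute constant $\beta\geq1$ such that for every real $w\geq1$, some $3$-regular graph $H$ has $\tw(H)>w$ and $|E(H)|\leq\beta w$. Indeed, $3$-regular expanders exist for every large even order \cite{Bollobas}, and expanders have linear treewidth \cite{GM}.
\end{enumerate}
Small models of cubic expanders have been used before as obstructions to separators, starting from a shallow clique minor \cite{BCDGK,Munaro}. Lemma~\ref{lem:model} provides them without passing through a clique.

We also use the following observation. Fix an $r$-shallow model $(S_x:x\in V(J))$ of $J$ in $G$, and a centre of each branch set. For each edge $xy\in E(J)$, fix a path $Q_{xy}$ between the two centres, consisting of a path of length at most $r$ in $G[S_x]$, an edge, and a path of length at most $r$ in $G[S_y]$. So $Q_{xy}$ has at most $2r+2$ vertices. Then
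\begin{equation}\label{eq:paths}
\text{every subgraph $J'$ of $J$ without isolated vertices is a minor of }\textstyle\bigcup_{xy\in E(J')}Q_{xy}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R\geq1$ be an integer, let
$$w:=(15c)^{1/\eps}\big(16\beta(r+1)R\big)^{1/\eps-1}\geq1,$$
and let $H$ be given by (T2). Since $|V(H)|\leq|E(H)|$, we have $|V(H)|+6R|E(H)|\leq7\beta Rw$.

Suppose that $\sep_R(J)>7\beta Rw$. By Lemma~\ref{lem:model}, $J$ contains a model of $H$ on at most $7\beta Rw$ vertices. Take a spanning tree of each branch set, and one edge of $J$ for each edge of $H$. This gives a subgraph $J'$ of $J$ that has no isolated vertices, has at most $8\beta Rw$ edges, and contains $H$ as a minor. By \eqref{eq:paths}, $H$ is a minor of a subgraph $G'$ of $G$ with at most $16\beta(r+1)Rw$ vertices. By (T1) and the choice of $w$,
$$w<\tw(H)\leq\tw(G')\leq15c\big(16\beta(r+1)Rw\big)^{1-\eps}=w,$$
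a contradiction. Hence, for every integer $R\geq1$,
\begin{equation}\label{eq:sep}
\sep_R(J)\leq7\beta Rw\leq(240\beta cR)^{1/\eps}(r+1)^{1/\eps-1}.
\end{equation}
Corollary~\ref{cor:poly} with $b=1/\eps$ gives $\scol_q(J)\leq512(960\beta cq)^{1/\eps}(r+1)^{1/\eps-1}$. The theorem follows with $C:=512\cdot960\beta$.
\end{proof}

The upper bound in Theorem~\ref{thm:strings} is the case $\eps=\frac12$ of Theorem~\ref{thm:main}, combined with the separator theorem of \cite{DRSW} quoted in Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:JW}]
Let $R\geq1$ be an integer, and let $h:=\lfloor2c(3R+1)^a\rfloor+2\leq4c(4R)^a$. The edge density of $K_h$ is $\frac{h-1}2>\nabla_{3R}(G)$, so $G$ contains no $3R$-shallow model of $K_h$. By Lemma~\ref{lem:model},
$$\sep_R(G)\leq h+3Rh(h-1)\leq3Rh^2\leq48\cdot16^ac^2R^{2a+1}.$$
By Corollary~\ref{cor:poly}, $\scol_r(G)\leq512\cdot48\cdot16^ac^2(4r)^{2a+1}=6144\,c^2(16r)^{2a+1}$.
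\end{proof}

\section{Optimality}\label{sec:opt}

The bounds on $\nabla_r$ are matched by known examples. For each $\eps\in(0,1)$, Dvo\v{r}\'ak \cite{Dvorak} showed that suitably subdivided complete graphs are $(\OO(1),\eps)$-separable and attain $\nabla_r=\Omega(r^{1/\eps-1})$. Karol and Wood \cite{KW} constructed string graphs with maximum density at most $d$ and $\nabla_r=\Omega(dr)$.

This section treats strong colouring numbers. We start from a lemma that is implicit in \cite{BCEJM,MU}.

\begin{lem}\label{lem:lower}
Let $A$ and $A'$ be non-empty sets of vertices in a graph $G$, and let $R\geq1$ be an integer. Suppose that for every set $Z$ of at most $s$ vertices, more than half of the pairs $(u,v)\in A'\times A$ are joined by a path of length at most $R$ in $G-Z$. Then $\scol_{4R}(G)>s$.
\end{lem}

\begin{proof}
Consider the heavy sets with respect to $A$ and $R$. By averaging over $u\in A'$, every set of at most $s$ vertices is disjoint from some heavy set. Fix an order $\preceq$. Choose a heavy set $B$ whose first vertex $v$ is as late as possible. It suffices to show that $\reach_{4R}(G,\preceq,v)$ meets every heavy set $B'$. This is clear if $v\in B'$. Otherwise, walk from $v$ inside $B$ to $B\cap B'$, and then inside $B'$ to the first vertex of $B'$, using at most $4R$ edges. The walk ends at a vertex that precedes $v$. The first vertex on the walk that precedes $v$ is not in $B$, so it is in $B'$, and it belongs to $\reach_{4R}(G,\preceq,v)$.
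\end{proof}

\subsection{Pyramids}

A \defn{dyadic interval of level $i$} is an interval $[p2^{-i},(p+1)2^{-i}]\subseteq[0,1]$ with $p$ an integer. It is the \defn{parent} of its two halves. Let $W_k$ be the graph on the dyadic intervals of levels $0,\dots,k$, in which each interval is adjacent to its parent and to the intervals of the same level with which it shares an endpoint.

\begin{lem}\label{lem:sheet}
Let $D\subseteq V(W_k)$ be closed under taking parents and contain no interval of level $k$. Then any two intervals of level $k$ are at distance at most $5|D|+2k$ in $W_k-D$.
\end{lem}

\begin{proof}
Let $T$ be the binary tree formed by $[0,1]$ and the halves of the members of $D$. It has $2|D|$ edges. Its leaves $F_0,\dots,F_{|D|}$, listed from left to right, tile $[0,1]$, and no subinterval of a leaf is in $D$. To travel between $F_{p-1}$ and $F_p$ in $W_k-D$, descend from the longer one towards their common endpoint until the levels agree, and then use one further edge. This takes at most $1+\dist_T(F_{p-1},F_p)$ steps. Since $\sum_p\dist_T(F_{p-1},F_p)\leq2|E(T)|$, all the leaves lie on a walk of length at most $5|D|$ in $W_k-D$. Each interval of level $k$ is within distance $k$, in $W_k-D$, of the leaf that contains it.
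\end{proof}

Fix a real number $\alpha>0$, and let $n_i:=2^{\lfloor\alpha i\rfloor}$. Consider a graph whose vertices are partitioned into \defn{levels} $V_0,\dots,V_k$ with $|V_i|=2^in_i$, where each vertex of $V_i$ with $i\geq1$ has a designated neighbour in $V_{i-1}$, called its \defn{parent}. A \defn{sheet} is a copy of $W_k$ in this graph that respects levels and parents. The graph is an \defn{$\alpha$-pyramid of height $k$} if there are non-empty sets $A,A'\subseteq V_k$ and a random choice of two sheets $W,W'$ (possibly equal) and vertices $u\in V(W)$, $v\in V(W')$ such that:
\begin{itemize}
\item each vertex of $V_i$ lies in $W$ with probability $1/n_i$, and likewise for $W'$,
\item $W$ and $W'$ always share a vertex of $V_k$, and
\item $(u,v)$ is uniformly distributed on $A'\times A$.
\end{itemize}

\begin{lem}\label{lem:pyramid}
For every $\alpha>0$ there is $\delta>0$ such that for every integer $r\geq1$ there is an integer $k\geq1$ for which every $\alpha$-pyramid $G$ of height $k$ satisfies $\scol_r(G)\geq\delta r^{1+\alpha}$.
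\end{lem}

\begin{proof}
Let $j\geq0$ be an integer, $s:=2^jn_j$, and $k:=\lceil((1+\alpha)j+4)/\alpha\rceil$. Then $n_k\geq16s$. Let $G$ be an $\alpha$-pyramid of height $k$, and let $Z\subseteq V(G)$ with $|Z|\leq s$. Let $D$ consist of the vertices of $Z$ and all their ancestors, so $|D\cap V_i|\leq\min\{s,2^in_i\}$ for each $i$. Since $n_{j+h}\geq2^{\alpha h-1}n_j$,
$$\mathbb{E}\,|D\cap V(W)|\leq\sum_{i\leq j}2^i+\sum_{h\geq1}\frac{s}{n_{j+h}}\leq\mu2^j,\qquad\text{where }\mu:=\frac2{1-2^{-\alpha}}.$$
So $|D\cap V(W)|>8\mu2^j$ with probability at most $\frac18$. Also, $W$ meets $D\cap V_k$ with probability at most $s/n_k\leq\frac1{16}$. If neither event occurs, then by Lemma~\ref{lem:sheet} any two vertices of $V(W)\cap V_k$ are at distance at most $40\mu2^j+2k$ in $G-Z$. This is at most $\lambda2^j$ for some integer $\lambda$ depending only on $\alpha$.

The same holds for $W'$. Hence $\dist_{G-Z}(u,v)\leq2\lambda2^j$ with probability at least $\frac58$. By Lemma~\ref{lem:lower}, $\scol_{8\lambda2^j}(G)>s\geq2^{(1+\alpha)j-1}$.

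Let $\delta:=\frac12(16\lambda)^{-1-\alpha}$. If $r\geq8\lambda$, then take the largest $j$ with $8\lambda2^j\leq r$. If $r<8\lambda$, then $\scol_r(G)\geq1$ suffices.
\end{proof}

\subsection{String Graphs}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:strings}]
A \defn{dyadic square of level $i$} is a product of two dyadic intervals of level $i$. Its \defn{cross} is the union of its horizontal and vertical midlines, and the \defn{tips} of the cross are the midpoints of the four sides. Let $G$ be the intersection graph of the crosses of the dyadic squares of levels $0,\dots,k$. The crosses are connected subgraphs of the planar grid of mesh $2^{-k-1}$, so $G$ is a string graph.

The cross of a square meets the crosses of its four quarters, and the crosses of the squares of the same level with which it shares a side. Thus each row of level-$k$ squares, together with the larger squares containing them, forms a sheet, and so does each column. Choose level-$k$ squares $u$ and $v$ independently and uniformly at random. Let $W$ be the sheet of the row of $u$, and let $W'$ be the sheet of the column of $v$. This shows that $G$ is a $1$-pyramid. By Lemma~\ref{lem:pyramid}, $\scol_r(G)=\Omega(r^2)$ for a suitable $k$.

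Orient each edge of $G$ from the larger square to the smaller, and between squares of the same level, rightwards or upwards. Let $F$ be a square of side $\ell$. It has at most two in-neighbours of the same level. The crosses of larger squares lie on the lines $x\in\ell\mathbb Z$ and $y\in\ell\mathbb Z$, so they meet the cross of $F$ only at its tips. Consider a tip $(x,y)$, where by symmetry $x\in\ell\mathbb Z$ and $y$ is an odd multiple of $\ell/2$. If it lies on the cross of a larger square $F'$, then it lies on the vertical midline of $F'$ and in the interior of $F'$. So $x$ determines the level of $F'$, and $(x,y)$ determines $F'$. Hence $F$ has in-degree at most $6$.

Finally, let $m:=\lfloor(d+1)/7\rfloor\geq d/12$, and let $G'$ be the string graph obtained by taking $m$ copies of each cross. It has an orientation with in-degrees at most $6m+(m-1)\leq d$, so its maximum density is at most $d$. Given an order of $V(G')$, order $V(G)$ according to the last copy of each vertex. If $w$ is in the $r$-reach of $v$ in $G$, then all $m$ copies of $w$ are in the $r$-reach of the last copy of $v$, via the last copies of the internal vertices of the path. Thus $\scol_r(G')\geq m\scol_r(G)=\Omega(dr^2)$.
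\end{proof}

\subsection{Sublinear Separators}

The next construction is a discrete, multi-scale version of the spaces of Laakso \cite{Laakso}.

\begin{prop}\label{prop:laakso}
For every $\eps\in(0,1)$ there are $c\geq1$ and $\delta>0$ such that for every integer $r\geq1$, some $(c,\eps)$-separable graph $G$ satisfies $\scol_r(G)\geq\delta r^{1/\eps}$.
\end{prop}

\begin{proof}
Let $\alpha:=1/\eps-1$ and $\Delta:=2^{\lceil\alpha\rceil}$. For $t\geq1$ let $\Sigma_t$ be a set of size $n_t/n_{t-1}\leq\Delta$. A point of $(0,1)$ has \defn{rank} $t$ if it is an odd multiple of $2^{-t}$. For $0\leq i\leq k$, let $V_i$ be the set of pairs $(I,x)$, where $I$ is a dyadic interval of level $i$ and $x\in\Sigma_1\times\dots\times\Sigma_i$. The parent of $(I,x)$ is obtained by replacing $I$ by its parent and dropping the last coordinate of $x$. Define $G$ on $V_0\cup\dots\cup V_k$ by joining each vertex to its parent, and joining $(I,x),(I',x')\in V_i$ whenever $I$ and $I'$ are distinct, share an endpoint $p$, and $x$ and $x'$ agree outside the coordinate given by the rank of $p$.

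\paragraph{$G$ is an $\alpha$-pyramid:}
Traverse the intervals of level $k$ from left to right. Start with a uniformly random $x$, and on passing an endpoint of rank $t$, resample $x_t$ uniformly. This selects one vertex of $V_k$ over each interval, and each selected $x$ is uniformly distributed. Endpoints interior to an interval of level $i$ have rank greater than $i$, so the first $i$ coordinates are constant within that interval. Hence the selected vertices and their ancestors form a sheet $W$, which contains each vertex of $V_i$ with probability $1/n_i$. Every coordinate is resampled at least once, so the first selected vertex $u$ and the last selected vertex $v$ are independent. Take $W':=W$, and let $A'$ and $A$ be the sets of vertices of $V_k$ over the first and last intervals. By Lemma~\ref{lem:pyramid}, $\scol_r(G)\geq\delta r^{1/\eps}$ for a suitable $k$.

\paragraph{$G$ is separable:}
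Let $U\subseteq V(G)$ with $n:=|U|\geq1$, and let $M:=12\Delta^3$. It suffices to delete $\OO_\eps(n^{1-\eps})$ vertices from $G[U]$ so that every component has at most $(1-1/M)n$ vertices. Repeating this at most $M$ times, each time in the largest component, then gives a balanced separator.

Regard each vertex as a descendant of itself. Choose a vertex $z=(I,x)$ with at least $n/M$ descendants in $U$, such that its level $i$ is maximum. Let $I^-$ and $I^+$ be the level-$i$ intervals immediately to the left and right of $I$, where these exist. Let $N$ be the set of vertices $(I',x')\in V_i$ such that $I'\in\{I^-,I,I^+\}$, and $x'$ agrees with $x$ outside the coordinates given by the ranks of the endpoints of $I$. Let $N^*$ be the set of proper descendants of vertices in $N$. Then $|N|\leq3\Delta^2$, and each vertex has at most $2\Delta$ children. By the choice of $z$, we have $|N^*\cap U|\leq6\Delta^3n/M=n/2$.

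Choose $p^-\in I^-$ and $p^+\in I^+$ uniformly at random; almost surely neither is a dyadic rational. If $I^-$ does not exist, put $p^-:=-1$, and if $I^+$ does not exist, put $p^+:=2$. Let $S$ consist of $N$ and the vertices of $N^*$ whose interval contains $p^-$ or $p^+$. Let $T$ consist of the vertices of $N^*$ whose interval lies in $(p^-,p^+)$. Every vertex of $N^*$ whose interval meets $(p^-,p^+)$ is in $S\cup T$.

We claim that every neighbour of a vertex in $T$ is in $S\cup T$. This is immediate for its parent and children. A neighbour on the same level is reached across an endpoint $p\in(p^-,p^+)$. Either $p$ has rank greater than $i$, or $p$ is an endpoint of $I$. In both cases the level-$i$ ancestor of the neighbour is in $N$, and the claim follows.

So each component of $G[U]-S$ lies in $T$ or is disjoint from $S\cup T$. In the first case it has at most $n/2$ vertices. In the second case it has at most $(1-1/M)n$ vertices, since all descendants of $z$ are in $S\cup T$.

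It remains to bound $|S\cap U|$. The set $N^*$ has at most $6\Delta^22^{h/\eps}$ vertices in $V_{i+h}$, and each of them is in $S$ with probability at most $2^{-h}$. Splitting the following sum at $2^h=n^\eps$ gives
$$\mathbb{E}\,|S\cap U|\leq3\Delta^2+\sum_{h\geq1}2^{-h}\min\{n,6\Delta^22^{h/\eps}\}=\OO_\eps(n^{1-\eps}).\qedhere$$
\end{proof}

\subsection{Polynomial Expansion}

The exponent $2a+1$ in Theorem~\ref{thm:JW} cannot be lowered. For $a=0$ this is shown by planar grids (see \cite{MU}). For $a>0$ we match the upper bound up to a polylogarithmic factor, which we have not been able to remove.

\begin{prop}\label{prop:JW}
For every $a>0$ there is a class of graphs on which $\nabla_r=\OO((r+1)^a)$, such that for infinitely many $r$ some graph $G$ in the class has $\scol_r(G)=\Omega(r^{2a+1}/(\log r)^{2a+2})$.
\end{prop}

\begin{proof}
For an integer $m\geq1$, let $L:=\lceil(m2^m)^{1/(2a)}\rceil$. For each $x\in\{0,1\}^m$ take a grid $\Gamma_x$ with $L$ rows and $(m+1)L$ columns. Divide its columns into blocks $0,\dots,m$, each of $L$ consecutive columns. Whenever $x$ and $y$ differ only in coordinate $i$, and for each $t\in\{1,\dots,L\}$, add a path of length $L$, called a \defn{link}, between the top vertices of the $t$-th columns of block $i$ in $\Gamma_x$ and $\Gamma_y$. Let $G$ be the resulting graph.

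The $L$ links between two grids can be drawn side by side along a single, possibly twisted, band. So $G$ has Euler genus at most $m2^m\leq L^{2a}$. By Euler's formula, graphs of Euler genus at most $g$ have edge density at most $\sqrt{3g/2}+3$ (see \cite{KW}). Hence $\nabla_r(G)\leq2L^a+3$, which is $\OO((r+1)^a)$ if $L<4r+2$.

Now suppose that $L\geq4r+2$, and let $J$ be an $r$-shallow minor of $G$. Choose $t\in\{1,\dots,L\}$ uniformly at random, and delete the $t$-th edge of every link. What remains is planar, and each path $Q_{xy}$ survives with probability at least $1-(2r+1)/L\geq\frac12$. By \eqref{eq:paths}, at least half of the edges of $J$ form a planar graph. So $\nabla_r(G)\leq6$.

For the lower bound, let $A'$ and $A$ be the unions of the first and of the last columns of the grids, respectively. Choose $(u,v)\in A'\times A$ uniformly at random, say with $u$ in row $t'$ of $\Gamma_x$ and $v$ in row $t$ of $\Gamma_y$. Walk from $u$ along row $t'$ to the $t$-th column of block $0$, then along this column to row $t$, and then rightwards along row $t$. On reaching the $t$-th column of a block $i\geq1$ with $x_i\neq y_i$, go up this column, along the link, and down to row $t$ of the other grid. This walk reaches $v$ in at most $6mL$ steps.

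Within block $i\geq1$, the walk visits only the grids indexed by $(y_1,\dots,y_{i-1},x_i,\dots,x_m)$ and $(y_1,\dots,y_i,x_{i+1},\dots,x_m)$. Each of these indices is uniformly distributed and independent of $t$, and only the $t$-th row, column and link are used. Within block $0$, only two rows and one column of $\Gamma_x$ are used. So each vertex of $G$ is on the walk with probability at most $4/(2^mL)$. By Lemma~\ref{lem:lower}, $\scol_r(G)>2^mL/9$ for $r:=24mL$. The result follows since $2^m\geq(L/2)^{2a}/m$ and $m\leq2a\log_2L$.
\end{proof}

\section{Colouring}\label{sec:col}

The \defn{acyclic chromatic number} $\chi_{\mathrm a}(G)$ is the least number of colours in a proper colouring of $G$ with no $2$-coloured cycle. Kierstead and Yang \cite{KY} proved that $\chi_{\mathrm a}(G)\leq\scol_2(G)$. So Theorems~\ref{thm:main} and~\ref{thm:strings} give the following.

\begin{cor}
Every $(c,\eps)$-separable graph $G$ satisfies $\chi_{\mathrm a}(G)\leq(2Cc)^{1/\eps}$, where $C$ is the constant in Theorem~\ref{thm:main}. For $h\geq2$ and $d\geq1$, every graph $G$ with maximum density at most $d$ and no $K_h^{(1)}$ induced minor satisfies $\chi_{\mathrm a}(G)=\OO((h\log h)^2d)$.
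\end{cor}

In particular, string graphs with maximum density at most $d$ have acyclic chromatic number $\OO(d)$, which improves the bound $\OO(d^6)$ in \cite{KW}. This is optimal, since $K_{2d+1}$ is a string graph with maximum density $d$.

Finally, a single order can serve all radii, at the cost of a polylogarithmic factor.

\begin{cor}
Every $(c,\eps)$-separable graph $G$ has a total order $\preceq$ such that for all $v\in V(G)$ and all integers $r\geq2$,
$$|\reach_r(G,\preceq,v)|=\OO_\eps\big((cr)^{1/\eps}\log^2r\big).$$
\end{cor}

\begin{proof}
Let $b:=1/\eps$ and $c':=(240\beta c)^b$. By \eqref{eq:sep}, $\sep_R(G)\leq c'R^b$ for all $R\geq1$. Let $s_j:=c'2^{(j+1)b}$ and $\kappa_j:=1024\,c'4^b(j+1)^22^{bj}$. Then $s_j\kappa_{j+1}/\kappa_j^2\leq1/(256(j+1)^2)$, so Lemma~\ref{lem:order} applies with base radius $1$. Given $r$, use its conclusion for $j=\lceil\log_2r\rceil$.
\end{proof}

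\end{document}
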